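\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\rm m}}
\newcommand{\Oo}{\mathcal O}
\newcommand{\srD}{\mathscr D}
\newcommand{\LG}{{}^{L}G}
\newcommand{\LT}{{}^{L}T}
\newcommand{\Bun}{\mathsf{Bun}}
\newcommand{\Hig}{\mathsf{Higgs}}
\newcommand{\Higt}{\widetilde{\mathsf{Higgs}}}
\newcommand{\LS}{\mathsf{LS}}
\newcommand{\Hk}{\mathsf{Hk}}
\newcommand{\Pf}{\mathsf{Pf}}
\newcommand{\Wh}{\mathsf{Wh}}
\newcommand{\Kos}{\mathsf{Kos}}
\newcommand{\Dol}{\op{Dol}}
\newcommand{\dR}{\op{dR}}
\newcommand{\MT}{\op{MT}}
\newcommand{\Ct}{\widetilde C}
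\newcommand{\ct}{\tilde c}
\newcommand{\Bsm}{B^{\rm sm}}
\newcommand{\bV}{\mathbf V}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Pbar}{\overline{\mathcal P}}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Jj}{\mathcal J}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Sd}{\mathfrak S_d}
\newcommand{\XX}{\mathbb X}

\title{Twistor Hecke eigensheaves over the whole Hitchin base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Higgs sheaf that nonabelian Hodge theory attaches to
the Hecke eigensheaf of an arbitrary irreducible local system on a
compact curve. Up to a twist by half-forms, it is a fiber of the
reflexive extension of the Poincar\'e bundle of the two dual Hitchin
systems. No condition is imposed on the cameral curve, and the
identification holds on the whole stack of bundles. We treat all
semisimple groups in genus at least $3$. In genus $2$ we treat $PGL_2$
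and the groups without a factor of type $A_1$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Eigensheaves and Higgs bundles}

Let $C$ be a smooth complex projective curve of genus $g\geq 2$, let
$G$ be a connected semisimple group, and let $\Bun$ be the stack of
$G$-bundles on $C$. The geometric Langlands correspondence
\cite{GR,GLC} attaches to an irreducible $\LG$-local system $\sigma$ a
Hecke eigensheaf $\Ff_\sigma$ on $\Bun$. Both $\sigma$ and
$\Ff_\sigma$ are semisimple, so both have Dolbeault counterparts. That
of $\sigma$ is a stable $\LG$-Higgs bundle $x$, lying over a point $b$
of the Hitchin base $B$. That of $\Ff_\sigma$ is furnished by the
twistor $\srD$-modules of Sabbah and Mochizuki. It is a coherent sheaf
$M_\sigma$ on $\Hig=T^\vee\Bun$. We would like to read off $M_\sigma$
from $x$.

Donagi and Pantev \cite{DP09,DP22} conjectured the answer when $b$ is
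general; see \cite[Conjecture 1.2]{DPS}. The Hitchin fibers of $G$ and
$\LG$ over $b$ are then dual to each other \cite{DP12}, so $x$
determines a line bundle $\Pp_x$ on the fiber $\Hig_b$. This line
bundle should be the spectral datum of the eigensheaf. They carried
out the program in rank $2$ on $\mathbb P^1$ with five marked points
\cite{DP22}.

The closest work to ours is that of Donagi, Pantev and Simpson
\cite{DPS}, for $G=PGL_2$. In genus $2$ they construct $M_\sigma$
together with its parabolic structure, assuming that the spectral
curve is smooth and unramified over the Weierstrass points. In any
genus they verify the conjecture for Drinfeld's eigensheaves, again
for general $b$.

\subsection{The case of a special eigenvalue}

Our aim is to allow any $b$, and any semisimple $G$. The genericity
assumption leaves out the local systems that matter most in Hodge
theory, since unitary local systems and variations of Hodge structure
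all lie over $b=0$. There the Hitchin fiber is the global nilpotent
cone, which is not reduced and has infinitely many components.

A candidate for $M_\sigma$ is suggested by Arinkin's Cohen--Macaulay
extension of the Poincar\'e bundle to integral spectral curves
\cite{Arinkin}. For its continuation to reduced spectral curves, and
its role in the Dolbeault Langlands correspondence in type $A$, see
\cite{Li,Toda}. These works concern coherent sheaves on the two
Hitchin systems. They do not compare the extension with eigensheaves
through nonabelian Hodge theory.

One cannot reach special $b$ by a formal specialization, because the
passages $x\mapsto\sigma$ and $\Ff_\sigma\mapsto M_\sigma$ are both
transcendental. The main point of the paper is that the composite
$x\mapsto M_\sigma$ is algebraic. We write $\Ff_\sigma$ as the top
cohomology of an integral over a power $C^d$ of the curve, in which a
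tensor construction on $\sigma$ is paired with kernels independent of
$\sigma$. As $C^d$ is projective, the same integral computes
$M_\sigma$, and it can be applied to the universal Higgs bundle.

The formula comes from a Koszul complex supported on the diagonal of
the moduli of local systems. The use of symmetric powers of the
cohomology of $C$ goes back to Laumon \cite{Laumon}, to the averaging
functors of \cite{FGV}, and to Lysenko \cite{Lysenko} for other
groups. It is also akin to Markman's description of the diagonal
\cite{Markman}. Our analysis of Hecke operators by their critical
locus follows \cite{DPS16,DPS}.

\subsection{Main theorems}

Let $S$ be the smooth variety of stable $\LG$-Higgs bundles with a
framing at one point. Put
\[
Y:=S\times_B\Hig .
\]
Let $\Bsm\subset B$ be the locus of smooth cameral curves, and let
$\Pp$ be the Poincar\'e line bundle on $Y|_{\Bsm}$. Let $\Pf$ be the
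Pfaffian square root of the canonical bundle of $\Bun$. Throughout,
$x\in S$ corresponds to $\sigma$ and maps to $b\in B$.

\begin{theorem}\label{mt:family}
Let $G$ be semisimple and $g\geq2$. There is a maximal Cohen--Macaulay
sheaf $\Qq$ on $Y$, flat over $S$, such that $\Qq_x\cong M_\sigma$ for
every irreducible $\sigma$. In particular $M_\sigma$ is a maximal
Cohen--Macaulay sheaf on the scheme-theoretic Hitchin fiber $\Hig_b$.
Its cycle is the fundamental cycle $[\Hig_b]$.
\end{theorem}

\begin{theorem}\label{mt:poincare}
Suppose that $g\geq3$, or that $g=2$ and $G$ has no factor of type
$A_1$. Then $Y$ is normal and $\Pp$ extends to a reflexive sheaf
$\Pbar$ on $Y$. On each connected component of $Y$ the extension is
unique up to a line bundle pulled back from $S$. It is Cohen--Macaulay
and flat over $S$, and for \emph{every} irreducible local system
$\sigma$ we have
\begin{equation}\label{eq:main}
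M_\sigma\;\cong\;\Pbar_x\otimes\Pf^{-1}
\end{equation}
on the whole stack $\Hig$.
\end{theorem}

In the setting of \cite{DPS} the Hitchin fibers become reducible in
codimension one, so the extension has to be specified. Let
$S^{\rm reg}\subset S$ be the locus where the spectral sheaf is
invertible. Over it the Poincar\'e bundle is a line bundle
$\Pp^{\det}$ given by a determinant of cohomology, see
\eqref{eq:det}.

\begin{theorem}\label{mt:genus2}
Suppose that $g=2$ and $G=PGL_2$, and let $\Pbar$ be the direct image
of $\Pp^{\det}$ from $Y|_{S^{\rm reg}}$ to $Y$. Then $\Pbar$ is
Cohen--Macaulay and flat over $S$, and \eqref{eq:main} holds for every
irreducible $\sigma$.
\end{theorem}

Over the very stable locus $\Bun^{\rm vs}$ the eigensheaf is a local
system, and the projection $\Hig_b\to\Bun$ is finite and flat.
Restricting \eqref{eq:main} gives the conjecture of Donagi and Pantev
without its genericity hypothesis.

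\begin{corollary}
In the situation of Theorem \ref{mt:poincare} or \ref{mt:genus2}, let
$\sigma$ be irreducible. The tame purely imaginary harmonic bundle of
$\Ff_\sigma|_{\Bun^{\rm vs}}$ has spectral cover
$\Hig_b|_{\Bun^{\rm vs}}$ and spectral sheaf
$\Pbar_x\otimes\Pf^{-1}$.
\end{corollary}

The factor $\Pf^{-1}$ accounts for the twists by $\Oo(2)$ on
$\mathbb P^3$, and by $\Oo(1)$ on the intersection of two quadrics, in
\cite[Theorem 1.3]{DPS}.

We do not compute the parabolic weights along the wobbly divisor, and
we do not treat groups with a central torus. In genus $2$, for groups
other than $PGL_2$ that have a factor of type $A_1$, we prove Theorem
\ref{mt:family} but not the identification \eqref{eq:main}.

\subsection{Structure of the paper}

Section \ref{sec:general} states the results that we quote. Section
\ref{sec:koszul} gives the integral formula for $\Ff_\sigma$, and
Section \ref{sec:family} uses it to construct $\Qq$. In Section
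\ref{sec:hecke} we show that $M_\sigma$ is a line bundle on $\Hig_b$
when $b\in\Bsm$. Section \ref{sec:flat} proves Theorem
\ref{mt:family}. Section \ref{sec:line} identifies the line bundle,
and Section \ref{sec:disc} proves Theorems \ref{mt:poincare} and
\ref{mt:genus2}.

\section{General considerations}\label{sec:general}

Fix distinct points $o,o'\in C$ and a theta characteristic $\kappa$.
The latter determines $\Pf$ and the Kostant sections. Let $T$ be the
Cartan torus of $G$, let $W$ be the Weyl group, and put
$\XX=X_*(T)=X^*(\LT)$. A \emph{chart} is a smooth map $U\to\Bun$ from
a quasi-projective variety.

Signs in Serre duality, in the Hecke operators and in $\Pp$ are fixed
as in class field theory. For $\Gm$, the pullback along
$c\mapsto\Oo(c)$ of an eigensheaf, of an invariant one-form, or of a
Poincar\'e bundle is the corresponding object on $C$.

\subsection{Hitchin systems}\label{ssec:hitchin}

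Both groups have the Hitchin base
$B=\Gamma(C,(\mathfrak t^\vee\otimes\omega_C)/W)$. The Hitchin map is
flat, with locally complete intersection fibers
\cite[\S2.2]{BD}, \cite{Ginzburg}. We write $\Hig^\gamma$ for the part
of topological type $\gamma\in\pi_1(G)$.

The variety $S$, with framings taken at $o$, carries a universal
family and is flat over $B$. It is homeomorphic to the variety of
framed irreducible local systems \cite{Simpson}. For a representation
$V$ of $\LG$ we write $V_\sigma$ for the associated local system and
$V_x$ for the associated Higgs bundle, viewed as a sheaf on
$T^\vee C$.

Let $\pi:\Ct_b\to C$ be the cameral curve, contained in the total
space of $\mathfrak t^\vee\otimes\omega_C$. Each $\lambda\in\XX$ gives
a section $\ct\mapsto\lambda(\ct)$ of $\pi^*\omega_C$. The regular
locus of $\Hig_b$ is a torsor under the smooth Picard stack $P_b$ of
torsors for the regular centralizer \cite{DG,Ngo}. The norm of the
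$T$-bundle $\Oo(\ct)^\lambda$ is a point $AJ_\lambda(\ct)\in P_b$, and
we write
\[
a_\lambda(E,\varphi,\ct):=AJ_\lambda(\ct)\cdot(E,\varphi).
\]
This is defined if $b\in\Bsm$, and for any $b$ if $\pi$ is \'etale at
$\ct$. In the second case it is the Hecke modification of type
$\lambda$ along the $T$-reduction near $\pi(\ct)$ given by $\varphi$
and $\ct$.

Suppose $b\in\Bsm$. We use the following from \cite{DP12} and
\cite[\S\S2--3]{CZ}. The curve $\Ct_b$ is connected, all Higgs bundles
over $b$ are regular and stable, and
$P_b\cong A_b\times BZ(G)\times\pi_1(G)$ with $A_b$ an abelian
variety. The differences $AJ_\lambda(\ct)-AJ_\lambda(\ct')$ generate
$A_b$. The stack ${}^LP_b$ is the stack of multiplicative line bundles
on $P_b$. If $y\in{}^LP_b$ induces the $\LT$-bundle $L(y)$ on $\Ct_b$,
then the corresponding line bundle $\Pp_y$ satisfies
$AJ_\lambda^*\Pp_y\cong L(y)_\lambda$.

The Kostant sections turn this duality into the line bundle $\Pp$ on
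$Y|_{\Bsm}$. For $\lambda$ dominant let
$L_{x,\lambda}\subset\pi^*V_x^\lambda$ be the highest weight line of
the tautological Borel reduction. Along the Kostant section it is a
power of $\pi^*\kappa$. Hence
\begin{equation}\label{eq:Ptrans}
a_\lambda^*\Pp_x\cong\Pp_x\boxtimes(L_{x,\lambda}\otimes\pi^*\kappa^m)
\quad\text{for some }m\in\zz .
\end{equation}

\subsection{Twistor \texorpdfstring{$\srD$}{D}-modules}

For a smooth quasi-projective $X$, let $\MT(X)$ be the category of
algebraic mixed twistor $\srD$-modules, possibly wild, whose
weight-graded pieces are purely imaginary. We call the twistor
parameter $z$. The following facts are due to Sabbah and Mochizuki;
see \cite{Sabbah}, \cite[Chapters 17--19]{MocWild} and
\cite[Chapters 7, 11, 13, 14]{MocMixed}.

\begin{description}
\item[(T1)] $\MT(X)$ is abelian and its underlying $\mathcal R$-modules
are flat over the $z$-line. Restriction to $z=1$ is an exact faithful
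functor $\dR$ to holonomic $\srD$-modules. Restriction to $z=0$ is an
exact functor $\Dol$ to coherent sheaves on $T^\vee X$.

\item[(T2)] For each $w$, the functor $\dR$ is an equivalence from pure
objects of weight $w$ to semisimple holonomic modules. Twisting by a
rank one twistor structure changes $w$ without changing the two
fibers.

\item[(T3)] The following operations exist on $\MT$ and lift those on
$\srD$-modules: $*$- and $!$-extension across a divisor, smooth
pullback, non-characteristic restriction, tensor product with a
harmonic bundle pulled back from a projective manifold, and projective
direct image of bounded complexes. All but the first preserve purity.
Smooth pullback, tensor product and projective direct image commute
with $\Dol$. For a smooth projective map $f$ of relative dimension
$n$, the direct image on the Dolbeault side is
$f_+M=Rf_*(\Omega_f^\bullet\otimes M)[n]$.

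\item[(T4)] The dual of an underlying $\mathcal R$-module is
concentrated in one degree and is flat over the $z$-line.
\end{description}

Note that the extensions in (T3) stay purely imaginary: their new
graded pieces come from nearby cycles, and the condition is defined
recursively through nearby cycles.

The \emph{asymptotic cycle} of a coherent sheaf of dimension $\dim X$
on $T^\vee X$ is the cycle of its associated graded sheaf for a good
filtration. It depends additively on the cycle of the sheaf, and it
does not vanish on a nonzero effective cycle.

\begin{lemma}\label{lem:CM}
For $\mathsf T\in\MT(X)$, the sheaf $\Dol\mathsf T$ is Cohen--Macaulay
of pure dimension $\dim X$. Its asymptotic cycle is the characteristic
cycle of $\dR\mathsf T$.
\end{lemma}

\begin{proof}
Duality commutes with derived restriction to $z=0$. By (T4),
$\mathcal Ext^i(\Dol\mathsf T,\Oo_{T^\vee X})$ therefore vanishes for
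$i\neq\dim X$. This is the first assertion.

Choose locally a good filtration on the $\mathcal R$-module
$\mathcal M$. By holonomicity, $\op{gr}\mathcal M$ is supported on
$\cc_z\times\Lambda$ with $\Lambda$ Lagrangian. Since $z-z_0$ is
injective on $\mathcal M$, the characteristic cycle of
$\mathcal M/(z-z_0)$ is the cycle of the cokernel minus that of the
kernel of $z-z_0$ on $\op{gr}\mathcal M$. Its coefficient on a
component $\Lambda_i$ is thus the multiplicity of $\op{gr}\mathcal M$
along $\cc_z\times\Lambda_i$, which does not depend on $z_0$.
\end{proof}

Suppose we have coherent sheaves on $T^\vee U$ for all charts,
compatible with smooth pullback of Higgs sheaves. Comparing the two
pullbacks to $U\times_\Bun U$ shows that each is supported
scheme-theoretically on $\Hig\times_\Bun U\subset T^\vee U$. So they
descend to $\Hig$.

\subsection{Hecke eigensheaves}

Let $\LS$ be the stack of de Rham $\LG$-local systems. It is smooth at
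irreducible points. We identify half-twisted $\srD$-modules on $\Bun$
with ordinary ones by means of $\Pf$. Let $\Bun_N^\kappa\to\Bun$ be the
stack of $N$-bundles twisted by $2\check\rho(\kappa)$; this map is
quasi-affine. Let $\Wh$ be the $!$-direct image of the exponential of
the Whittaker character, that is, the vacuum Poincar\'e object of
\cite{GR}.

Let $\op{Rep}(\LG)_{C^d}$ be the usual factorization category. The
objects of its heart are $\srD$-modules on $C^d$, acted on at each
point $(c_1,\dots,c_d)$ by one copy of $\LG$ for each distinct $c_i$.
The Satake functor is exact and sends them to kernels on the Hecke
stack. Twisting by the universal local system and taking de Rham
cohomology over $C^d$ gives a functor $\op{Loc}$ to
$\op{QCoh}(\LS)$.

\begin{description}
\item[(L1)] $\op{QCoh}(\LS)$ acts on $\srD$-modules on $\Bun$. The
Hecke operator of $\mathcal A\in\op{Rep}(\LG)_{C^d}$, integrated over
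$C^d$, is the action of $\op{Loc}(\mathcal A)$, compatibly with
permutations \cite[\S4]{Gai}, \cite[\S1]{GR}.

\item[(L2)] View an irreducible $\sigma$ as a map
$\op{Spec}\cc\to\LS$. After a fixed shift of $\Wh$, the eigensheaf
$\Ff_\sigma=(\sigma_*\cc)\star\Wh$ is a regular holonomic module with
nilpotent singular support. For each irreducible representation $\rho$
of the finite group $\op{Aut}(\sigma)$, the multiplicity object
$\op{Hom}_{\op{Aut}(\sigma)}(\rho,\Ff_\sigma)$ is simple. The first
Whittaker coefficient of $\Ff_\sigma$ is one-dimensional. See
\cite[Theorem 6.1.3]{GR} and \cite{FR,GLC}.

\item[(L3)] For such a module, the dimension of the first Whittaker
coefficient is the multiplicity of the characteristic cycle along the
component of the nilpotent cone that meets the Kostant section
\cite[\S1.4]{FR}.
\end{description}

By (L2) and (T2), $\Ff_\sigma$ lifts on each chart to a pure twistor
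module. The Dolbeault fibers descend to $\Hig$. \emph{This is the
definition of $M_\sigma$.}

We also need an observation from \cite[\S6]{GR}, whose proof we
recall.

\begin{lemma}\label{lem:CC}
The characteristic cycle of $\Ff_\sigma$ is locally constant in the
irreducible local system $\sigma$.
\end{lemma}

\begin{proof}
On Betti sheaves with nilpotent singular support, the microstalk at a
general point of a component of the nilpotent cone commutes with
limits and colimits. So it is corepresented by a compact object. The
Betti form of the equivalence \cite{GR} takes this object to a
coherent complex $\mathcal G$, and takes $\Ff_\sigma$ to
$\sigma_*\cc$. The multiplicity is therefore, up to sign, the Euler
characteristic of the fiber of $\mathcal G$ at $\sigma$. On the smooth
locus $\mathcal G$ is perfect, so this number is locally constant.
\end{proof}

\section{An integral formula for the eigensheaf}\label{sec:koszul}

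\subsection{A compactification of the dual group}

Fix a faithful representation $\bV$ of $\LG$ that contains a trivial
summand. Then $\LG$ embeds in $\mathbb P(\op{End}\bV)$. Let
$\overline G$ be its closure. The degree $m$ part $R_m$ of the
homogeneous coordinate ring of $\overline G$ is spanned by the matrix
coefficients of $\bV^{\otimes m}$. By complete reducibility,
\begin{equation}\label{eq:Rm}
R_m=(\bV^\vee)^{\otimes m}\otimes_{\op{End}_{\LG}(\bV^{\otimes m})}
\bV^{\otimes m}.
\end{equation}

\begin{lemma}\label{lem:boundary}
If $[\psi]\in\overline G-\LG$, then the stabilizer of the image of
$\psi$ is a proper parabolic subgroup.
\end{lemma}

\begin{proof}
By the Cartan decomposition of the loop group, $\psi$ is a two-sided
translate of the projector onto the lowest weight space
$\bV_{\min}$ of a nonzero cocharacter. A parabolic subgroup preserves
$\bV_{\min}$. Since $\bV$ is faithful with trivial determinant, the
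lowest weight is negative. So the cocharacter acts nontrivially on
$\det\bV_{\min}$, and $\bV_{\min}$ is not stable under the semisimple
group $\LG$.
\end{proof}

\subsection{A Koszul complex}

Let $\Jj^{-1}$ be the extension of the trivial connection on
$C-\{o,o'\}$ that is a $*$-extension at $o$ and a $!$-extension at
$o'$. Put $\Jj^0=\delta_o$. The residue defines a complex
$\Jj=[\Jj^{-1}\to\Jj^0]$.

Let $\tau$ be the universal local system on $\LS$ and let $\sigma$ be
irreducible. The de Rham cohomology of
$\Jj^{-1}\otimes\bV_\sigma^\vee\otimes\bV_\tau$ is a vector bundle
$\Tt_\sigma$ on $\LS$, of rank $2g(\dim\bV)^2$. Indeed the
$!$-extension kills the bottom cohomology and the $*$-extension kills
the top cohomology. Dual to the residue is a complex
\begin{equation}\label{eq:cobound}
\op{Hom}(\bV_{\tau,o},\bV_{\sigma,o})\longrightarrow\Tt_\sigma^\vee ,
\end{equation}
which computes the de Rham cohomology of
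$\op{Hom}(\bV_\tau,\bV_\sigma)$ on $C-\{o'\}$.

Twist $\overline G$ and $R_m$ by the torsors $\sigma_o$ and $\tau_o$.
We get a projective fibration $\overline G_\sigma\to\LS$ and vector
bundles $R_{m,\sigma}$. The residue $\Tt_\sigma\to R_{1,\sigma}$ gives
a Koszul complex
\[
\Kos_\sigma=\Big[\cdots\to\textstyle\bigwedge^2\Tt_\sigma\otimes
R_{d-2,\sigma}\to\Tt_\sigma\otimes R_{d-1,\sigma}\to R_{d,\sigma}\Big],
\]
ending in degree $0$. We fix $d$ so large that
$R_m=R\Gamma(\overline G,\Oo(m))$ for $m\geq d-2g(\dim\bV)^2$. This
choice does not depend on $\sigma$.

\begin{proposition}\label{prop:koszul}
Every cohomology sheaf of $\Kos_\sigma$ is a finite sum of copies of
$\sigma_*\cc$. We have $H^0(\Kos_\sigma)=\sigma_*\cc$, compatibly with
$\op{Aut}(\sigma)$.
\end{proposition}

\begin{proof}
By the choice of $d$, $\Kos_\sigma$ is the direct image from
$\overline G_\sigma$ of the Koszul complex of the section
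\eqref{eq:cobound} of $\Tt_\sigma^\vee(1)$, twisted by $\Oo(d)$. The
section vanishes where $\psi$ extends to a horizontal map
$\bV_\tau\to\bV_\sigma$ on $C-\{o'\}$. Such a map is regular at $o'$,
since the connections are.

At a zero, the image of $\psi$ is invariant under the monodromy of
$\sigma$. By Lemma \ref{lem:boundary}, $[\psi]$ lies in the open part
$\op{Isom}(\tau_o,\sigma_o)$. Over any base scheme, a horizontal map
that comes from an isomorphism of $\LG$-torsors at $o$ does so
everywhere. The zero scheme therefore classifies a local system $\tau$
with an isomorphism $\tau\cong\sigma$. It is the reduced point
$\sigma:\op{Spec}\cc\to\LS$.

Koszul homology sheaves are modules over the structure sheaf of the
zero scheme, and the one in degree $0$ is that structure sheaf.
Finally, $\Oo(1)$ is equivariantly trivial on $\LG$.
\end{proof}

\subsection{Translation into Hecke operators}

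For $I\subset\{1,\dots,d\}$ with complement $I^c$, put
\[
\Jj_I=(\Jj^{-1})^{\boxtimes I}\boxtimes(\Jj^0)^{\boxtimes I^c},
\qquad
\mathsf E_I=\op{End}_{\LG}(\bV^{\otimes I^c}).
\]
The module $\Jj_I$ is supported where $c_i=o$ for $i\in I^c$. Along
this locus the semisimple algebra $\mathsf E_I$ acts on the left on
the object $\bV^{\boxtimes d}$ of $\op{Rep}(\LG)_{C^d}$, and on the
right on the local system $(\bV_\sigma^\vee)^{\boxtimes d}$. Define
\begin{equation}\label{eq:A}
\mathcal A_\sigma^{-i}=\bigoplus_{|I|=i}
(\bV_\sigma^\vee)^{\boxtimes d}\otimes_{\mathsf E_I}
(\Jj_I\otimes\bV^{\boxtimes d}).
\end{equation}
Since $\mathsf E_I\subset\mathsf E_{I-\{j\}}$, the differential of
$\Jj^{\boxtimes d}$ descends. We obtain an $\Sd$-equivariant complex
$\mathcal A_\sigma$ in the heart of $\op{Rep}(\LG)_{C^d}$.

\begin{corollary}\label{cor:formula}
Apply the Hecke operator of $\mathcal A_\sigma$ to $\Wh$, integrate
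over $C^d$, and take $\Sd$-invariants. The result lies in degrees
$\leq0$, and its $H^0$ is $\Ff_\sigma$, compatibly with
$\op{Aut}(\sigma)$.
\end{corollary}

\begin{proof}
By \eqref{eq:Rm}, $\op{Loc}$ takes the summand of \eqref{eq:A} indexed
by $I$ to the vector bundle
$\Tt_\sigma^{\otimes I}\otimes R_{d-i,\sigma}$. Permutations of $I^c$
act trivially. Permutations of $I$ act with the Koszul sign, because
$\Jj^{-1}$ is in odd degree. Thus
$\op{Loc}(\mathcal A_\sigma)^{\Sd}=\Kos_\sigma$, and by (L1) our
object is $\Kos_\sigma\star\Wh$. Now use Proposition
\ref{prop:koszul} and the fact that $(\sigma_*\cc)\star\Wh$ is
concentrated in degree $0$.
\end{proof}

\section{Construction of the family}\label{sec:family}

\subsection{Kernels independent of the eigenvalue}

Let $U$ be a chart. Let $\Hk_d$ be the support, in the Hecke stack
over $C^d$, of the Satake kernel of $\bV^{\boxtimes d}$. The fiber
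product
\[
\Sigma=\Bun_N^\kappa\times_\Bun\Hk_d\times_\Bun U
\]
is quasi-affine over a scheme projective over $C^d\times U$, so it is
quasi-projective. Choose an $\Sd$-equivariant closed embedding
$\Sigma\subset Z^\circ\times C^d\times U$ over $C^d\times U$, where
$Z^\circ$ is the complement of a divisor in a smooth projective
$\Sd$-variety $Z$. Let
\[
f:Z\times C^d\times U\to U
\]
be the projection.

The Satake kernel, tensored with the Whittaker exponential, is a
semisimple holonomic module supported on $\Sigma$. By (T2) it lifts,
with its equivariant structure, to a pure object $K$. For each $I$ we
define $K_I\in\MT(Z\times C^d\times U)$ by three operations:
\begin{itemize}
\item for $i\in I^c$, pass to the cokernel of the map to the
$*$-extension across $c_i=o$;
\item for $i\in I$, take the $*$-extension across $c_i=o$ and the
$!$-extension across $c_i=o'$;
\item take the $!$-extension from $Z^\circ$ to $Z$.
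\end{itemize}
The Satake kernel is locally acyclic over $C^d$. So the first two
operations amount to tensoring with $\Jj_I$, and the first is a
non-characteristic restriction, whose result is pure. By (T2) the
action of $\mathsf E_I$ lifts to that restriction, and hence to $K_I$.
The natural maps $K_I\to K_{I-\{j\}}$ are $\mathsf E_I$-linear, as can
be checked after applying the faithful functor $\dR$.

\subsection{Twistor and Dolbeault complexes}

\begin{proposition}\label{prop:family}
There is a coherent sheaf $\Qq$ on $S\times\Hig$ whose ordinary
restriction to $\{x\}\times\Hig$ is $M_\sigma$, for every $x\in S$.
\end{proposition}

\begin{proof}
Give $\bV_\sigma$ its harmonic metric. The $K_I$ form an
$\Sd$-equivariant complex $\mathcal K_\sigma$ in $\MT$, with terms
\[
\mathcal K_\sigma^{-i}=\bigoplus_{|I|=i}
(\bV_\sigma^\vee)^{\boxtimes d}\otimes_{\mathsf E_I}K_I .
\]
By base change and the projection formula, the de Rham fiber of
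$(f_+\mathcal K_\sigma)^{\Sd}$ is the pullback to $U$ of the object of
Corollary \ref{cor:formula}. Here and below we absorb into $f_+$ a
shift that is independent of $\sigma$. By (T1),
$(f_+\mathcal K_\sigma)^{\Sd}$ lies in degrees $\leq0$. Its $H^0$ is a
mixed twistor module $\mathsf T_{\sigma,U}$ with de Rham fiber
$\Ff_\sigma|_U$.

Let $\bV_S$ be the universal Higgs bundle on $S\times C$. Form the
complex $\mathcal K_S$ of Higgs sheaves, parametrized by $S$, with
terms
\[
\mathcal K_S^{-i}=\bigoplus_{|I|=i}
(\bV_S^\vee)^{\boxtimes d}\otimes_{\mathsf E_I}\Dol K_I .
\]
The terms are flat over $S$ because $\mathsf E_I$ is semisimple. The
fiber at $x$ is $\Dol\mathcal K_\sigma$. Since $f$ is projective,
$(f_+\mathcal K_S)^{\Sd}$ is a bounded coherent complex on
$S\times T^\vee U$. By (T3) its derived fiber at $x$ is
$\Dol(f_+\mathcal K_\sigma)^{\Sd}$. All these fibers lie in degrees
$\leq0$, hence so does the complex, by Nakayama's lemma. Its $H^0$,
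which we call $\Qq_U$, therefore commutes with base change:
\begin{equation}\label{eq:fiber}
(\Qq_U)_x=\Dol\mathsf T_{\sigma,U}.
\end{equation}

Two choices of $Z$ are dominated by their product. Direct image along
either projection carries $K_I$ to $K_I$, with no other cohomology. By
the projection formula, $\Qq_U$, $\mathsf T_{\sigma,U}$ and
\eqref{eq:fiber} are canonically independent of $Z$. They also commute
with smooth pullback in $U$. So they descend to a sheaf $\Qq$ on
$S\times\Hig$ and a mixed twistor module $\mathsf T_\sigma$ on $\Bun$.

It remains to compare $\Dol\mathsf T_\sigma$ with $M_\sigma$. The
group $\op{Aut}(\sigma)$ acts on $\mathsf T_\sigma$. By (L2), each
multiplicity object for this action has a simple de Rham fiber, so its
weight filtration has only one step. Thus $\mathsf T_\sigma$ is a
direct sum of pure objects, and (T2) gives
$\Dol\mathsf T_\sigma\cong M_\sigma$.
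\end{proof}

\section{Abelianized Hecke}\label{sec:hecke}

\subsection{The critical locus}

For a dominant $\lambda$, let $\Hk^\lambda$ classify modifications
$E'$ of type $\lambda$ of a bundle $E$ at a point $c$. Let
$\mathcal Y$ be the functorial resolution of its closure. The maps
\[
\Bun\stackrel{p}{\longleftarrow}\mathcal Y
\stackrel{q}{\longrightarrow}\Bun\times C,
\qquad p=E',\quad q=(E,c),
\]
are smooth, since the closure is locally a product over either side,
and $q$ is projective. The decomposition theorem and the Hecke
property give $H^0q_+p^*\Ff_\sigma\cong\Ff_\sigma\boxtimes V_\sigma$.
Here $V$ is the sum of $V^\lambda$ and of some $V^\mu$ with
$\mu<\lambda$.

For a coherent sheaf $M$ on $\Hig$ put
$\mathsf H_\lambda(M)=H^0q_+p^*M$, a sheaf on $\Hig\times T^\vee C$.
By (T2) and (T3),
\begin{equation}\label{eq:hecke}
\mathsf H_\lambda(M_\sigma)\cong M_\sigma\boxtimes V_x .
\end{equation}

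Let $\Gamma$ be the scheme-theoretic locus of pairs
$(y,\varphi')\in\mathcal Y\times_\Bun\Hig$ such that $p^*\varphi'$
vanishes on the fibers of $q$. It maps properly to
$\Hig\times T^\vee C$. The relative Dolbeault complex is a Koszul
complex. Its cohomology sheaves are supported on $\Gamma$, and the top
one is $(p^*M\otimes\omega_q)|_\Gamma$.

The next computation is familiar from the study of singular supports
\cite{NY}.

\begin{lemma}\label{lem:crit}
Suppose that a point of $\Gamma$ lies over the stratum $\Hk^\mu$ and
maps to $(E,\varphi,c,\xi)$. Then $\varphi=\varphi'$ away from $c$,
and $\xi=\mu(\ct)$ for a point $\ct$ over $c$ of the cameral curve of
$\varphi$.
\end{lemma}

\begin{proof}
The resolution is equivariant for changes of trivialization and of
local coordinate, and each orbit submerses onto its image. So the
relation $p^*\varphi'=q^*(\varphi,\xi)$ holds on the tangent space of
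$\Hk^\mu$.

With $c$ fixed, this tangent space is
$H^1(C,\mathfrak g_E\cap\mathfrak g_{E'})$. Serre duality gives
$\varphi=\varphi'$ away from $c$. Choose a trivialization in which the
modification is given by $\mu(t-c)$, with $t$ a local coordinate. As
$\varphi$ is regular for both bundles, $\varphi(c)$ lies in the
parabolic subalgebra defined by $\mu$. Moving $c$ deforms $E'$ by the
principal part $\mu/(t-c)$, with the sign of our conventions. Hence
$\xi=\langle\mu,\varphi(c)\rangle$. The Levi component of
$\varphi(c)$ has the same invariants as $\varphi(c)$, and $\mu$ is
central in the Levi. This gives the second assertion.
\end{proof}

Suppose now that $\lambda$ is regular. Let $\Higt$ be the pullback to
$\Hig$ of the universal cameral curve, and put
\[
e:\Higt\to\Hig\times T^\vee C,\qquad
e(E,\varphi,\ct)=(E,\varphi,\lambda(\ct)).
\]
Let $\Higt{}^\circ$ be the locus where $\nu(\ct)\neq0$ for every
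nonzero difference $\nu$ of two weights of $V^\lambda$. These
differences include a multiple of each coroot, so $\pi$ is \'etale
there.

\begin{lemma}\label{lem:trans}
On $\Higt{}^\circ$ the map $e$ is an immersion, and near its image
$\mathsf H_\lambda(M)$ is canonically
$e_*(a_\lambda^*M\otimes\omega_q)$. Moreover
$\omega_q\cong a_\lambda^*\Pf\otimes\Pf^{-1}\otimes\pi^*\kappa^m$ for
some integer $m$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:crit}, a point of $\Gamma$ over $e(\Higt{}^\circ)$
lies over the open stratum. By properness the same holds over a
neighborhood.

On the open stratum, the tangent space to the fiber of $q$ is
$\mathfrak g_E/(\mathfrak g_E\cap\mathfrak g_{E'})$. So $\Gamma$
classifies modifications together with a Higgs field regular for both
bundles. In other words it is the zero scheme of the vector field that
$\varphi$ induces on the orbit $\op{Gr}^\lambda$. Suppose $\varphi(c)$
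is regular semisimple, and conjugate $\varphi$ into the Cartan
subalgebra on the formal disc. The zeros are then the $|W|$ fixed
points of $T$. They are nondegenerate, since every root of $\varphi$
is a unit. So this part of $\Gamma$ is the \'etale locus of $\Higt$,
with $a_\lambda$ and $e$ as its two projections.

The conditions defining $\Higt{}^\circ$ separate the sheets, so $e$ is
an immersion. There are then no higher direct images, and $H^0q_+$ is
the top Koszul homology.

For the last assertion, the ratio of the Pfaffians of
$\mathfrak g_{E'}\otimes\kappa$ and $\mathfrak g_E\otimes\kappa$ is
the inverse determinant of the isotropic quotient
$(\mathfrak g_E/(\mathfrak g_E\cap\mathfrak g_{E'}))\otimes\kappa$
\cite[\S\S4.2--4.6]{BD}. This is $\omega_q$ up to a power of $\kappa$.
\end{proof}

\subsection{Smooth Hitchin fibers}

\begin{proposition}\label{prop:smooth}
If $b\in\Bsm$, then $M_\sigma$ is a line bundle on $\Hig_b$.
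\end{proposition}

\begin{proof}
No nonzero $\lambda\in\XX$ vanishes identically on the irreducible
curve $\Ct_b$. Otherwise its $W$-conjugates, and hence some coroot,
would vanish too. So for very general $\ct\in\Ct_b$ the map
$\lambda\mapsto\lambda(\ct)$ is injective on $\XX$.

Let $(E,\varphi)$ be in the support of $M_\sigma$. Let $b'$ be its
Hitchin invariant, and choose $\ct'\in\Ct_{b'}$ over $c=\pi(\ct)$. We
apply \eqref{eq:hecke} and Lemma \ref{lem:crit}. For every
$\lambda\in\XX$ they give an element $u(\lambda)\in\XX$, in the convex
hull of $W\lambda$, with
\[
\lambda(\ct)=u(\lambda)(\ct').
\]
Comparing ranks shows that evaluation at $\ct'$ is injective as well.
So $u$ is an injective endomorphism of $\XX$, and $|\det u|\geq1$. It
does not increase a $W$-invariant Euclidean norm, so it is an
isometry. Hence $u(\lambda)\in W\lambda$ for all $\lambda$. A lattice
is not a finite union of sublattices of smaller rank, so $u\in W$.
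Therefore $b'(c)=b(c)$ for very general $c$, and $b'=b$.

By Lemma \ref{lem:CM}, $M_\sigma$ is Cohen--Macaulay, with cycle
$\sum_\gamma m_\gamma[\Hig_b^\gamma]$. The weight $\lambda$ has
multiplicity one in $V$. Comparing generic lengths in
\eqref{eq:hecke} and Lemma \ref{lem:trans} gives
$m_{\gamma+\lambda}=m_\gamma$ for regular dominant $\lambda$. So all
the $m_\gamma$ have a common value $m$.

The Hitchin map is flat and $\Gm$-equivariant, so the asymptotic cycle
of any Hitchin fiber is $[\Hig_0]$. By Lemma \ref{lem:CM} the
characteristic cycle of $\Ff_\sigma$ is $m[\Hig_0]$. By (L2) and (L3),
$m=1$. The ideal of $\Hig_b$ then annihilates $M_\sigma$ generically,
and hence everywhere. A maximal Cohen--Macaulay sheaf on a smooth
stack is locally free.
\end{proof}

\section{Flatness}\label{sec:flat}

\begin{proof}[Proof of Theorem \ref{mt:family}]
We work on a chart. Every component of $S$ meets $S|_{\Bsm}$. By the
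preceding proof and Lemma \ref{lem:CC}, the characteristic cycle of
$\Ff_\sigma$ is $[\Hig_0]$ for every irreducible $\sigma$. Hence
$\Qq_x=M_\sigma$ and $Y_x=\Hig_b$ have the same asymptotic cycle.

Choose general parameters $t_1,\dots,t_r$ at $x\in S$. Let $S_k$ be
the germ $t_{k+1}=\dots=t_r=0$, and let $\Qq_k$ and $Y_k$ be the
restrictions to $S_k$. For $k\geq1$ the generic point of $S_k$ lies
over $\Bsm$. By Proposition \ref{prop:smooth}, over that point $\Qq_k$
has the cycle of $Y_k$. Let $\Qq_k'$ be the quotient of $\Qq_k$ by its
$t_k$-power torsion.

The sheaf $\Qq'_1$ has cycle $[Y_1]$. So the quotient $\Qq_1'/t_1$ of
$\Qq_x$ has cycle $[Y_x]$. The difference $[\Qq_x]-[Y_x]$ is thus
effective with zero asymptotic cycle. We conclude that
$[\Qq_x]=[Y_x]$.

Localize at a closed point of the support of $\Qq_x$. We show by
induction that $\Qq_k$ is Cohen--Macaulay and flat over $S_k$, with
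cycle $[Y_k]$. For $k=0$ this is Lemma \ref{lem:CM} and the equality
just proved.

For $k\geq1$, the sheaf $\Qq_k'/t_k$ is a quotient of $\Qq_{k-1}$. So
$\dim\Qq_k'\leq\dim Y_k$, and $[\Qq_k']\geq[Y_k]$. Cutting by $t_k$
gives
\[
[\Qq_k'/t_k]\geq[Y_{k-1}]=[\Qq_{k-1}].
\]
The kernel of $\Qq_{k-1}\to\Qq_k'/t_k$ therefore has smaller
dimension. It vanishes, because $\Qq_{k-1}$ is Cohen--Macaulay. This
kernel is the reduction modulo $t_k$ of the torsion of $\Qq_k$, so the
torsion vanishes by Nakayama's lemma. Thus $t_k$ is a nonzerodivisor,
and $\Qq_k$ is Cohen--Macaulay and flat over $S_k$. Its associated
points lie over the generic point of $S_k$, so its cycle is $[Y_k]$.

For $k=r$ we find that $\Qq$ is flat and Cohen--Macaulay, of length
one at the generic points of $Y$. The ideal of $Y$ annihilates it at
those points, and hence everywhere.
\end{proof}

\section{The spectral line bundle}\label{sec:line}

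In this section we assume that $g\geq3$, or that $SL_2$ is not a
direct factor of $G$. This covers Theorems \ref{mt:poincare} and
\ref{mt:genus2}.

Let $k_0\subset\cc$ be a countable algebraically closed field over
which $C$, $\kappa$, $S$ and $\Qq$ are defined. Let $x$ be a generic
point, over $k_0$, of a component of $S$, and put $k=k_0(x)$. The
fibers of this component over $\Bsm$ are smooth and connected. So
$k_0(b)$ is algebraically closed in $k$. Theorem \ref{mt:family} shows
that $M_\sigma=\Qq_x$ is defined over $k$, which allows us to use
monodromy arguments.

\subsection{Two monodromy arguments}

\begin{lemma}\label{lem:divisors}
A $k$-rational divisor on $\Ct_b$, supported on the zeros of finitely
many nonzero $\nu\in\XX$, is linearly equivalent to a multiple of
$\pi^*\omega_C$.
\end{lemma}

\begin{proof}
In terms of basic invariants, the evaluation map
$C\times B\to(\mathfrak t^\vee\otimes\omega_C)/W$ is a surjection of
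vector bundles. So the universal cameral curve is an affine bundle
over $\mathfrak t^\vee\otimes\omega_C$, and the divisor $\nu=0$ in it
is integral. Its fiber over $k$ is therefore a single reduced closed
point. This point is the divisor of a section of $\pi^*\omega_C$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Suppose that the class of $y\in{}^LP_b$ is fixed by
$\op{Aut}(\cc/k)$ and that $L(y)$ is trivial. Then $y$ is trivial.
\end{lemma}

\begin{proof}
The regular centralizer $J$ of $\LG$ is a subsheaf of
$J^1=(\pi_*\LT)^W$. The $J^1$-torsor induced by $y$ is an equivariant
structure on the trivial $\LT$-bundle, so it is a cocycle
$W\to\LT$. This structure is locally trivial on $C$. Evaluating at a
fixed point of a simple reflection $s_\alpha$, we see that the cocycle
takes a value $\check\alpha(z_\alpha)$ on $s_\alpha$. Choose
$t\in\LT$ with $\alpha(t)=z_\alpha$ for all simple roots $\alpha$. The
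cocycle is the coboundary of $t$. Hence $y$ comes from
$H^0(J^1/J)/H^0(J^1)$.

By \cite{DG}, only direct factors $SO_{2n+1}$ of $\LG$ contribute to
$J^1/J$. Such a factor contributes one copy of $\zz/2$ at each zero of
its invariant in $H^0(\omega_C^{2n})$, and $H^0(J^1)$ maps onto the
diagonal. So the corresponding component of $y$ is a subset of these
zeros, modulo complementation.

Our hypothesis excludes $(n,g)=(1,2)$. Hence $\omega_C^{2n}$ is very
ample, and the monodromy on the $4n(g-1)\geq8$ zeros is the full
symmetric group. The only invariant class is that of the empty set.
\end{proof}

\subsection{Comparison with the Poincar\'e bundle}

\begin{proposition}\label{prop:generic}
For $x$ as above, $M_\sigma\otimes\Pf\cong\Pp_x$.
\end{proposition}

\begin{proof}
Let $\lambda$ be regular and dominant. Consider the line bundle
$(e^*\mathsf H_\lambda(M_\sigma))^{\vee\vee}$ on
$\Hig_b^\gamma\times\Ct_b$. Lemma \ref{lem:trans} identifies it with
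$a_\lambda^*M_\sigma\otimes\omega_q$ away from the divisors $\nu=0$.
This identification is canonical, so it is defined over $k$. By Lemma
\ref{lem:divisors} the two line bundles differ by a power of
$\pi^*\omega_C$.

On the other hand, \eqref{eq:hecke} identifies the first of them with
$M_\sigma\boxtimes(\lambda^*V_x)^{\vee\vee}$, where
$\lambda:\Ct_b\to T^\vee C$. The natural map
$L_{x,\lambda}\to\lambda^*V_x$ is $k$-rational, and it is an
isomorphism away from the same divisors. So $L_{x,\lambda}$ and
$(\lambda^*V_x)^{\vee\vee}$ also differ by a power of
$\pi^*\omega_C$.

Put $D=M_\sigma\otimes\Pf\otimes\Pp_x^{-1}$. Using \eqref{eq:Ptrans}
and the formula for $\omega_q$, we obtain on each component
\begin{equation}\label{eq:D}
a_\lambda^*D\cong D\boxtimes\pi^*\kappa^m
\quad\text{for some }m\in\zz .
\end{equation}
Thus $D$ is invariant under translation by the differences
$AJ_\lambda(\ct)-AJ_\lambda(\ct')$. Regular dominant coweights
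generate $\XX$, so $D$ is invariant under $A_b$ and is numerically
trivial. Taking degrees along $\Ct_b$ in \eqref{eq:D} gives $m=0$.

On the neutral component of $P_b=\Hig_b$ we can now write
$D\cong\Pp_y$ for a unique class $y\in{}^LP_b$. This class is fixed by
$\op{Aut}(\cc/k)$. By \eqref{eq:D}, $L(y)$ is trivial. Lemma
\ref{lem:kernel} shows that $D$ is trivial on the neutral component.
By \eqref{eq:D} again, it is trivial on all components.
\end{proof}

\begin{corollary}\label{cor:extends}
After twisting $\Qq$, on each connected component of $Y$, by a line
bundle from $S$, the sheaf $\Qq\otimes\Pf$ restricts to $\Pp$ over
$\Bsm$.
\end{corollary}

\begin{proof}
Over $\Bsm$ each component of $Y$ is smooth and proper over $S$, with
connected fibers. The line bundle $\Qq\otimes\Pf\otimes\Pp^{-1}$ is
trivial on very general fibers. By the see-saw theorem it comes from
$S|_{\Bsm}$. Since $S$ is smooth, that line bundle extends to $S$.
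\end{proof}

\section{Extension across the discriminant}\label{sec:disc}

\subsection{Hitchin fibers in codimension one}

We use two results of Ng\^o for a generically \'etale cameral cover.
Their proofs apply over $\cc$.

First, the regular locus is dense in each affine Springer fiber
\cite[\S3.10]{Ngo}. Modifying a Higgs bundle at its finitely many
irregular points, we deduce that the regular locus is dense in
$\Hig_b$.

Second, let $W_b\subset W$ be the monodromy group of $\Ct_b$, and let
$I_b$ be the normal subgroup generated by inertia. For $s\in\LT$ let
$W_s^\circ$ be the Weyl group of the connected centralizer of $s$.
Then the character group of $\pi_0(P_b)$ consists of the $s$ that are
fixed by $W_b$ and satisfy $I_b\subset W_s^\circ$
\cite[Proposition 4.10.3]{Ngo}.

\begin{lemma}\label{lem:codim}
Outside a closed subset of codimension $\geq2$ in $B$, the fiber
$\Hig_b^\gamma$ has a dense regular locus. It is also irreducible,
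unless $g=2$ and the component of $b$ along a factor of type $A_1$ is
the square of a one-form.
\end{lemma}

\begin{proof}
Evaluating at two general points of $C$ shows that the discriminant
vanishes identically only in codimension $\geq2$. For any other $b$
the regular locus is dense. If $\pi_0(P_b)=\pi_1(G)$, each
$\Hig_b^\gamma$ is irreducible. If not, there is a noncentral $s$ as
above.

Let $\Phi_s\subsetneq\Phi$ be the roots of the centralizer of $s$. Put
\[
r=\tfrac12|\Phi-\Phi_s|,\qquad
\ell=\op{rk}\Phi-\op{rk}\Phi_s ,
\]
so that $r\geq\max(\ell,1)$. The point $b$ lifts to a section of
$(\mathfrak t^\vee\otimes\omega_C)/W_s^\circ$, twisted by an \'etale
cover with group $W_b/(W_b\cap W_s^\circ)$. There are finitely many
choices of $W_s^\circ$ and of the cover.

The twisted quotient is a vector bundle
$\bigoplus_e\omega_C^e\otimes\mathbb L_e$. Here $\mathbb L_e$ is a
local system with finite monodromy, whose rank is the number of basic
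invariants of $W_s^\circ$ of degree $e$. In particular
$\op{rk}\mathbb L_1=\ell$. By Riemann--Roch the space of sections has
dimension
\[
(g-1)(\op{rk}\Phi+|\Phi_s|)+h^0(\mathbb L_1^\vee).
\]
Since $\dim B=(g-1)(\op{rk}\Phi+|\Phi|)$, its image has codimension at
least $(2g-2)r-h^0(\mathbb L_1^\vee)$.

This number is $\geq2$ unless $g=2$, $r=\ell=1$ and $\mathbb L_1$ is
trivial. In that case $\Phi=\Phi_s\cup\{\pm\alpha\}$ with $\Phi_s$ in
a hyperplane. So $\alpha$ spans a factor of type $A_1$, and the
corresponding component of $b$ is a square.
\end{proof}

The stack $Y$ is Cohen--Macaulay and flat over $S$, and it is smooth
over $\Bsm$. By Lemma \ref{lem:codim} and the flatness of $S\to B$,
its fibers are generically smooth outside codimension $2$ in $S$.
Hence $Y$ is normal, and the maximal Cohen--Macaulay sheaf $\Qq$ is
reflexive of rank one.

\begin{proof}[Proof of Theorem \ref{mt:poincare}]
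By Corollary \ref{cor:extends}, $\Qq\otimes\Pf$ is a reflexive
extension of $\Pp$. Any other extension differs from it by a Weil
divisor supported over $B-\Bsm$.

Work on one connected component of $Y$. By flatness, a prime component
of this divisor dominates a prime divisor of $S$. By Lemma
\ref{lem:codim} it is the full inverse image of that divisor, with
multiplicity one. So the two extensions differ by a line bundle from
$S$. Such a twist does not change the fibers over $S$. The remaining
assertions follow from Theorem \ref{mt:family}.
\end{proof}

\subsection{The case of \texorpdfstring{$PGL_2$ in genus $2$}{PGL2 in genus 2}}

Now let $g=2$ and $G=PGL_2$. The cameral curve is the spectral curve.
A point of $S^{\rm reg}$ has spectral sheaf $N\otimes\pi^*\kappa$,
where $N$ is a line bundle with trivialized norm. A point of $\Hig_b$
is a spectral sheaf $L$, taken modulo line bundles from $C$. Put
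\begin{equation}\label{eq:det}
\Pp^{\det}_{(N,L)}=\det R\Gamma(N\otimes L)\otimes\det R\Gamma(L)^{-1}.
\end{equation}
The trivialization of the norm makes this invariant under twisting $L$
from $C$. Replacing $L$ by $L(\ct)$, for a smooth point $\ct$,
multiplies it by the line $N_{\ct}$. Over $\Bsm$ it is the usual
expression for $\Pp$, up to line bundles from $S$.

\begin{proof}[Proof of Theorem \ref{mt:genus2}]
By Lemma \ref{lem:codim} applied to $SL_2$, the complement of
$S^{\rm reg}$ has codimension $\geq2$. As $\Qq$ is reflexive, it
suffices to compare it with $\Pp^{\det}$ over $S^{\rm reg}$. Arguing
as in the previous proof, we may assume that
\[
\Qq\otimes\Pf\cong\Pp^{\det}(\Xi),
\]
where $\Xi$ is a Weil divisor supported over the locus
$\Delta\subset S$ of squares $b=\eta^2$. We must show that $\Xi$ comes
from $S$ on each connected component of $Y$.

Take a very general $x\in\Delta$. The form $\eta$ has two zeros
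$u,u'$, and $\Oo(u-u')$ is not torsion. The spectral curve consists of
two copies $C_1,C_2$ of $C$, meeting at $u$ and $u'$. The components
$Y_i$ of $\Hig_b$ are indexed by
\[
i=\deg L|_{C_1}-\deg L|_{C_2}\in\zz ,
\]
and the parity of $i$ is the topological type. We use the same
notation for the corresponding divisors of $Y$ over an analytic
neighborhood of $x$, and write $\Xi=\sum n_iY_i$.

\smallskip\noindent
\emph{Symmetry.} An invertible spectral sheaf of bidegree $(d_1,d_2)$
gives a degree zero Higgs bundle when $d_1+d_2=2$. The two invariant
subbundles have degrees $d_j-2$, so stability forces $(1,1)$. The line
bundles of this bidegree with given norm form a connected variety. It
follows that the space of pairs $(x,\eta)$ with $x\in S^{\rm reg}$,
$b=\eta^2$ and $\eta$ having simple zeros is irreducible. Monodromy in
$\Delta$ can thus exchange $C_1$ and $C_2$. Therefore $n_i=n_{-i}$.

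\smallskip\noindent
\emph{Translation.} Choose a local section $\ct$ of the spectral curve
through a general point of $C_1$. Let $a$ be translation by $2\ct$, so
that $a(Y_i)=Y_{i+2}$. The line bundle $\Pp^{\det}_x$ is
$a$-invariant. So is $M_\sigma\otimes\Pf$, by \eqref{eq:hecke} and
Lemma \ref{lem:trans} for the fundamental coweight.

Restrict to the open set where $L$ is locally free at one node at
least. There $\Hig$ is smooth, and so is $Y$, because $S\to B$ is
smooth at $x$. We conclude that the Cartier divisor
\[
a^*\Xi-\Xi=\sum m_iY_i,\qquad m_i=n_{i+2}-n_i,
\]
has trivial line bundle on the fiber over $x$.

On our open set, $Y_i$ meets only $Y_{i+2}$ and $Y_{i-2}$, along two
disjoint nonempty divisors $D_+$ and $D_-$. Subtracting $m_i$ times
the inverse image of $\Delta$, we find that
\[
(m_{i+2}-m_i)D_++(m_{i-2}-m_i)D_-
\]
is principal on the component $Y_i$ of $\Hig_b$. The complement of
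$D_+\cup D_-$ is the $\Gm$-bundle over $\op{Jac}(C)$ with class
$\Oo(u-u')$. This class is not torsion, so all units on the complement
are constant. Hence $m_{i\pm2}=m_i$.

\smallskip
On each parity class, $n_i$ is thus an affine function of $i$. It is
also even, so it is constant. This says that $\Xi$ is a multiple of
the inverse image of $\Delta$ on each connected component of $Y$.
Theorem \ref{mt:family} now gives the result.
\end{proof}

\end{document}
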